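\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\title{A quasipolynomial height gap for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
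If a finite subset of $\GL_d(\Qbar)$ generates a group that is not virtually solvable, then its normalized height is at least some $\epsilon_d>0$ (Breuillard 2011). The gap $\epsilon_d$ tends to $0$ as $d$ grows, and Breuillard has asked whether it does so at a polynomial rate.

We prove that $\epsilon_d\geq \exp(-C(\log d)^4)$, with no assumption on the set, on its field of definition or on the Jordan form of its elements. One of the tools is a bound of Jordan--Minkowski type that holds for sets of unitary matrices and survives small errors.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the constant in the following theorem.

\begin{thm}[Height gap \cite{Bre11}]\label{thm:bre}
For every $d\geq 2$ there is an $\epsilon_d>0$ such that every finite set $F\subset \GL_d(\Qbar)$ either generates a virtually solvable group or satisfies $\hh(F)\geq \epsilon_d$.
\end{thm}

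To define the \emph{normalized height} $\hh(F)$, take a number field $L$ with $F\subset \GL_d(L)$. Normalize each place $v$ of $L$ so that it extends a standard absolute value of $\mathbb{Q}$, and give it the weight $w_v=[L_v:\mathbb{Q}_v]/[L:\mathbb{Q}]$. Then
\[\hh(F)=\sum_v w_v\log^+\varrho_v(F),\qquad
\varrho_v(F)=\lim_{k\to\infty}\max_{g\in F^k}\|g\|_v^{1/k}.\]
From now on $\epsilon_d$ denotes the largest constant for which the theorem holds.

Theorem \ref{thm:bre} is a non-abelian counterpart of Lehmer's problem. It underlies the uniform Tits alternative \cite{Bre08}. It also gives a Margulis lemma that improves with the degree of the field; here is the simplest case.

\begin{cor}[cf.\ \cite{FHR}]\label{cor:marg}
Let $q$ be a quadratic form over a totally real field $L$, of signature $(m,1)$ at one place and definite at the others. Let $x\in\mathbb{H}^m$. Then the elements of $\SO(q,\mathcal{O}_L)$ that move $x$ by less than $\epsilon_{m+1}[L:\mathbb{Q}]$ generate a virtually solvable group.
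\end{cor}
\begin{proof}
These elements form a finite set $F$. Only the indefinite place contributes to $\hh(F)$, and there $\log\varrho_v(F)$ is at most the largest displacement of $x$.
\end{proof}

How small is $\epsilon_d$? There are examples showing that $\epsilon_d=O(1/d)$, and Breuillard has asked whether $\epsilon_d\geq d^{-O(1)}$; see \cite[\S 4]{CHL}. No bound is worked out in \cite{Bre11}. Chen, Hurtado and Lee \cite{CHL} gave a second proof, which bounds $\epsilon_d$ in terms of the length of an almost law on $\U(d)$ and the time needed to escape from the hypersurface that the law defines. Their estimate for the first quantity is doubly exponential in $d$. They suggest attacking the second by means of Babai's conjecture on diameters of finite simple groups. We know of no better estimate in the literature.

Our main result does not reach a polynomial bound, but it does reach a quasipolynomial one.

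\begin{thm}\label{thm:main}
Let $F\subset\GL_d(\Qbar)$ be a finite set generating a group that is not virtually solvable. Then
\[\hh(F)\geq e^{-C(\log d)^4},\]
where $C$ is an absolute constant.
\end{thm}

The set $F$ need not be symmetric. The proof uses neither almost laws nor the classification of finite simple groups. It calls on Theorem \ref{thm:bre} only for groups of bounded dimension. Much of the work is done by the following statement, which has no arithmetic in it.

\begin{thm}\label{thm:jordan}
There are absolute constants $C,N_0$ with the following property. Let $N\geq\max(d,N_0)$ and $K\geq e^{C(\log N)^3}$ be integers. Let $A\subset \U(d)$ be finite. Assume that no element of $(A^{-1}A)^K$ has an eigenvalue $\lambda$ with
\[1/K<|\lambda-1|<1/N.\]
Then $A$ is a union of at most $N^{Cd}$ sets of diameter $\leq 1/K$.
\end{thm}

Comparing volumes would give $N^{O(d^2)}$. The group of permutation matrices shows that $N^{O(d)}$ is the right order. It is essential for us that the exponent be proportional to $d$.

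\emph{Overall idea.} We may assume that $F$ generates a dense subgroup of a classical group of large rank. Suppose that $\hh(F)$ is very small. Then $F$ is nearly unitary at most infinite places. Moreover, the eigenvalues of short words are roots of unity, and so short words represent few elements. Since their traces are algebraic integers, these traces cannot be distributed like those of a compact classical group. It follows that some tensor representation has an almost invariant vector.

After rescaling, the orbit of such a vector looks like an orbit of a group of Euclidean motions. In dimension $m$, a random walk visits $\Lambda^{cm}$ well-separated points, where $\Lambda$ is at our disposal. By Theorem \ref{thm:jordan}, there are only $N^{Cm}$ rotational parts. Hence some short word acts almost as a translation. We use this twice: first to show that an almost invariant vector must be extremely close to invariant, and then to split an irreducible representation.

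Several ingredients have a history. Bounding commutators at all places at once is in the tradition of Frobenius and Blichfeldt \cite{Bli}. Our use of integrality goes back to Burnside's theorem on zeros of characters \cite[Ch.~3]{Isa}. Harmonic cocycles, and the martingales and covariance operators attached to them, come from work around Gromov's theorem \cite{Kle}, \cite{LP}, \cite{Oza}, \cite{EO}. Lemma \ref{lem:poly} is a rank argument of the kind found in \cite{DGS}. In Lemma \ref{lem:halve} we take pointwise stabilizers in sets rather than groups, and let a short random walk replace a uniformly random element; both devices are taken from the study of permutation groups \cite{BBS}, \cite{HS}, \cite[\S 2]{Hel}. The final step is a Newton iteration, as in \cite{Kaz}.

\emph{Further perspectives.} Breuillard's question remains open. Three of our four logarithms come from the size of $K$ in Theorem \ref{thm:jordan}. If that theorem held with $K=N^{O(1)}$, the exponent $4$ would become $2$. The fourth logarithm is the cost of finding, in \S\ref{subs:middle}, a long range of times over which a covariance operator has roughly constant norm. We do not see how to avoid it.

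\emph{Notation.} We write $\|\cdot\|$ for the norm of a vector or the operator norm of a matrix, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The bracket $[X,Y]$ means $XY-YX$. The orthogonal projection onto a subspace $W$ is $P_W$. The length of a word $w$ is $|w|$, and $h(\alpha)$ is the Weil height of an algebraic number $\alpha$.

\section{Toolbox}

\subsection{Reduction to a simple group}

Let $\G$ be a connected simple algebraic group of adjoint type over $L$, with Lie algebra $\g$ of dimension $n$. We regard $\G$ as a subgroup of $\GL(\g)$, and enlarge $L$ whenever convenient.

\begin{defn}
Elements $s_1,\dotsc,s_r\in\G(L)$ are \emph{$\epsilon$-small} if, for each place $v$, there is a norm on $\g\otimes\overline{L_v}$, Hermitian for $v\mid\infty$ and ultrametric otherwise, such that $\|s_i^{\pm1}\|_v\leq e^{\epsilon_v}$ for all $i$. Here $\epsilon_v\geq 0$ is required to vanish for almost all $v$ and to satisfy $\sum_v w_v\epsilon_v\leq\epsilon$.
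\end{defn}

A reduction of the following kind is made in \cite{Bre11}. We need one whose losses are polynomial.

\begin{lem}\label{lem:reduce}
Let $F$ be as in Theorem \ref{thm:main}. There are a group $\G$ as above, with $n\leq d^2$, and $r=O(n^2)$ elements of $\G$ that generate a Zariski-dense subgroup and are $\epsilon$-small for every $\epsilon>d^{O(1)}\hh(F)$.
\end{lem}
\begin{proof}
Take the Lie algebra of the Zariski closure of $\langle F\rangle$, divide it by its radical, and let $\g$ be a simple ideal of the quotient. The elements of $\langle F\rangle$ that preserve $\g$ and act on it by inner automorphisms form a subgroup of index $\leq 6d^2$, with dense image in $\G$. The Schreier graph of this subgroup is finite, hence strongly connected. The subgroup is therefore generated by positive words in $F$ of length $\leq 12d^2$.

At most $n^2$ of these words suffice to generate the algebra $\End(\g)$. A subgroup of $\G$ that is irreducible on $\g$ is either dense or finite. Suppose it is finite, and make it unitary. By a lemma of Frobenius \cite[Ch.~14]{Isa}, the elements of a finite unitary group at distance $<1/2$ from $1$ commute with each other. Their logarithms span an invariant abelian subalgebra of $\g$, which must be $0$. Thus the subgroup is $1/2$-separated, and has order $e^{O(n^2)}$. Adding $O(n^2)$ further words one at a time, we therefore reach a set $F'$ whose image $\{s_1,\dotsc,s_r\}$ generates a dense subgroup.

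We have $\hh(F')\leq 12d^2\hh(F)$. Conjugation by $g\in\GL_d$ has norm at most $\|g\|_v^d/|\det g|_v$, and so
\[\log^+\varrho_v(\{s_i\})\leq d\log^+\varrho_v(F')+\sum_{f\in F'}\log^+|\det f|_v^{-1}.\]
Since $h(\det f)\leq d\,\hh(F')$, it follows that $\hh(\{s_i\})\leq d^{O(1)}\hh(F)$.

For $\delta>\log^+\varrho_v(\{s_i\})$, each $s_i$ has norm $\leq e^\delta$ with respect to
\[\|x\|'=\sup_{k\geq0}\ \max_{g\in\{s_i\}^k}e^{-k\delta}\|gx\|_v.\]
For almost all $v$ we can take $\delta=0$. If $v\mid\infty$, let $\mathcal{B}$ be the unit ball of the dual norm, and pass to the Hermitian form $\int_{\mathcal{B}}|\xi(x)|^2d\xi$. Since $\det s_i=1$ and the transpose of $s_i$ maps $\mathcal{B}$ into $e^\delta\mathcal{B}$, we now have $\|s_i\|\leq e^{(n+1)\delta}$. Finally, $\|s_i^{-1}\|\leq\|s_i\|^{n-1}$ at every place, by singular values in the Hermitian case and by Cayley--Hamilton in the ultrametric case.
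\end{proof}

\subsection{Random walks and unitary operators}

Let $\F$ be the free group on the letters $s_1,\dotsc,s_r$. Let $\mu$ give mass $1/2$ to the identity and mass $1/4r$ to each $s_i^{\pm1}$. Write $X_j$ for a product of $j$ independent elements of law $\mu$. If $u$ is a unitary representation of $\F$, then $u(\mu)=\E\,u(X_1)$ satisfies $0\leq u(\mu)\leq1$. Hence
\begin{equation}\label{eq:diff}
\E\|u(X_j)x-x\|^2=2\langle(1-u(\mu)^j)x,x\rangle\leq\frac{j}{2r}\sum_i\|u(s_i)x-x\|^2,
\end{equation}
with equality for $j=1$.

If $Q$ is Hermitian and $f$ is $\ell$-Lipschitz on its spectrum, then
\begin{equation}\label{eq:lip}
\|[Z,f(Q)]\|_2\leq \ell\,\|[Z,Q]\|_2
\end{equation}
for every $Z$, as one sees in an eigenbasis of $Q$. We shall also use a standard fact on perturbations: if an $m\times m$ matrix is within $\delta$ of a unitary matrix, their eigenvalues can be matched to within $2m\delta$.

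\subsection{Martingales visit many points}

Brownian motion in high dimension is unlikely to hit a given small ball. We need a discrete version of this fact.

\begin{lem}\label{lem:spread}
Let $N\geq10^3$ and $\Lambda\geq4$ be integers, $0<D\leq N$, and $M=(N\Lambda)^{10}$. Let $\nu$ be a finitely supported probability measure on $\F$, and let $1\in A\subset\F$. Assume that the $\nu$-random walk stays in $A$ for $M$ steps with probability $\geq3/4$.

Let $Y$ be a map from $\F$ to a real Euclidean space, with $Y(1)=0$. Assume that, for every $g\in A$ and for $g'$ of law $\nu$, the vector $\xi=Y(gg')-Y(g)$ satisfies
\[\|\E\xi\|\leq\frac1M,\qquad \E\|\xi\|^2\geq1,\qquad \E\|\xi\|^4\leq N,\qquad \E\langle\xi,x\rangle^2\leq\frac{\|x\|^2}{D}\quad\text{for all $x$}.\]
Then $Y(A)$ contains at least $\Lambda^{D/40}$ points at mutual distances $\geq1$.
\end{lem}
\begin{proof}
Let $a=(N\Lambda)^3$ and $\sigma=100Na$. Put $\xi'=\xi$ if $\|\xi\|\leq a$, and $\xi'=0$ otherwise. Then $\Prob(\xi'\neq\xi)\leq N/a^4$, $\|\E\xi'\|\leq2N/a^3$ and $\E\|\xi'\|^2\geq1-N/a^2$. Therefore
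\begin{equation}\label{eq:drift}
\E\left(2\langle x,\xi'\rangle+\|\xi'\|^2\right)\geq0.9\qquad\text{for $\|x\|\leq4\Lambda\sigma$.}
\end{equation}
Let $Y_j$ be the sum of the first $j$ truncated increments along the walk. Stop at the first time $\tau$ at which an increment has been truncated, or the walk is outside $A$, or $\|Y_\tau\|\geq\Lambda\sigma$, or $\tau=M$. By (\ref{eq:drift}), $0.9\,\E\tau\leq(2\Lambda\sigma)^2$, and so $\Prob(\tau=M)<1/100$. A truncation occurs with probability $\leq MN/a^4<1/100$. Hence, with probability $\geq1/2$, the process moves inside $Y(A)$ by steps of length $\leq a$ and ends in
\[Z=\{y\in Y(A):\Lambda\sigma\leq\|y\|\leq2\Lambda\sigma\}.\]
A single such path contains $\Lambda$ points at mutual distances $\geq 1$. We may thus assume that $p=D/40$ exceeds $1$.

Fix $y\in Z$, and let $f(x)=(\|x\|^2+\sigma^2)^{-p}$. We claim that $f(Y_j-y)$ is a supermartingale up to time $\tau$. For $x=Y_j-y$, we have $f(x+\xi')=f(x)(1+z)^{-p}$, where
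\[z=\frac{2\langle x,\xi'\rangle+\|\xi'\|^2}{\|x\|^2+\sigma^2}.\]
Since $|z|\leq1/50N$, we have $(1+z)^{-p}\leq1-pz+p(p+1)z^2$. Moreover,
\[\E z\geq\frac{0.9}{\|x\|^2+\sigma^2},\qquad \E z^2\leq\frac{9/D}{\|x\|^2+\sigma^2}.\]
As $9(p+1)/D<0.9$, the claim follows. It gives us that $\Prob(\|Y_\tau-y\|\leq\sigma)\leq(2/\Lambda^2)^p$. A maximal $\sigma$-separated subset of $Z$ must then have at least $\frac12(\Lambda^2/2)^p\geq\Lambda^p$ elements.
\end{proof}

\section{Counting unitary matrices without small angles}

In this section we prove Theorem \ref{thm:jordan}. Throughout, $N$ is larger than an absolute constant. For $g$ unitary, let $\rk(g)$ be the number of eigenvalues of $g$ at distance $\geq1/2N$ from $1$, counted with multiplicity.

The first step is to show that $\rk(a^{-1}b)$ is small for many pairs $a,b$.

\begin{lem}\label{lem:poly}
Let $1\leq m\leq N$ and $0<\delta\leq N^{-5}$. Let $a,b$ be independent and uniformly distributed on a finite multiset in $\U(m)$. Assume that every eigenvalue $\lambda$ of every $a^{-1}b$ satisfies $|\lambda-1|\leq\delta$ or $|\lambda-1|\geq1/2N$. Then
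\[\E\,\delta^{2\rk(a^{-1}b)}\geq N^{-O(m)}.\]
\end{lem}
\begin{proof}
For $g\in\U(m)$, define
\[f(g)=\frac1{2\pi i}\oint_{|z|=2}\left(\frac{1+z}{2}\right)^{N^4}\frac{(z-1)^{m-1}}{\det(z-g)}\,dz.\]
Then $f(1)=1$. We have $1/\det(z-g)=\sum_{j\geq0}\chi_j(g)z^{-m-j}$, where $\chi_j$ is the character of the $j$th symmetric power. Thus $f$ is a linear combination of the $\chi_j$ with $j\leq N^4$, and the matrix $(f(a^{-1}b))_{a,b}$ has rank at most $\sum_{j\leq N^4}\chi_j(1)^2\leq(N^4+1)^{2m}$. Every matrix $Z$ satisfies $|\tr Z|^2\leq\operatorname{rank}(Z)\|Z\|_2^2$. Hence
\begin{equation}\label{eq:lower}
\E|f(a^{-1}b)|^2\geq(N^4+1)^{-2m}.
\end{equation}

Let $g=a^{-1}b$ and $\theta=1/2N$. We replace the contour by two: the circle $|z-1|=2\delta$, and the boundary of the $(\theta^2/16)$-neighborhood of the arc $\{z:|z|=1,\ |z-1|\geq\theta\}$. On the first, $|\det(z-g)|\geq\delta^{m-\rk g}(\theta/2)^{\rk g}$, so it contributes at most $2^{m+1}(4N\delta)^{\rk g}$. On the second, $|1+z|/2\leq1-\theta^2/16$ and $|\det(z-g)|\geq(\theta^2/16)^m$, so it contributes at most
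\[3\,(48/\theta^2)^m e^{-N^2/64}\leq\tfrac12(N^4+1)^{-m}.\]
Comparing with (\ref{eq:lower}), we obtain the lemma.
\end{proof}

Now let $A$ be as in Theorem \ref{thm:jordan}, and write $G_j=(A^{-1}A)^j$. For $j\leq K/2$, two elements of $G_j$ are at distance either $\leq1/K$ or $\geq1/N$. Being at distance $\leq1/K$ is thus an equivalence relation on $G_j$. Let $H(j)$ be the logarithm of the number of classes. By volume, $H(j)=O(d^2\log N)$.

Let $C_1$ be a large absolute constant, and set
\[\eta=e^{-C_1(\log N)^2},\qquad k=\lceil16d/\eta^2\rceil.\]
We may assume that $1/K\leq\eta^2$. Say that a set $B$ \emph{agrees} on a subspace $W$ if $\|(a-b)P_W\|\leq\eta$ for all $a,b\in B$. In the next lemma the subspace grows while the precision stays the same; this is what allows us to iterate.

\begin{lem}\label{lem:halve}
Let $4kj\leq K$ and $H=H(2kj)$. Let $B\subset G_j$ be a non-empty set that agrees on a subspace $W$ of codimension $m\geq1$. Then some $B'\subset B$ agrees on a subspace of codimension $\leq m/2$ and satisfies
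\[\log\frac{|B|}{|B'|}=O\left(m\log N+\frac{H\log N}{\log(1/\eta)}\right).\]
The implied constant does not depend on $C_1$.
\end{lem}
\begin{proof}
We first apply Lemma \ref{lem:poly} on $W^\perp$. Translating $B$ on the left changes no quotient $a^{-1}b$, so we may assume that $1\in B$. Then $\|P_W(a-1)\|=\|(a-1)P_W\|\leq\eta$ for $a\in B$. Write $\bar g$ for the compression of $g$ to $W^\perp$. For $a,b\in B$ and $g=a^{-1}b$, we have $\|\bar a^*\bar b-\bar g\|\leq\eta^2$. In particular, $\bar a$ is within $\eta^2$ of a unitary operator $\tilde a$.

Let $V_g$ be the sum of the eigenspaces of $g$ counted by $\rk(g)$. Every unit vector $x\in V_g$ equals $(g-1)x'$ with $\|x'\|\leq N$, and so $\|P_Wx\|\leq N\eta$. Hence the compression of $(g-1)P_{V_g}$ to $W^\perp$ has exactly $\rk(g)$ non-zero singular values, all $\geq0.9/N$. This compression is within $4\eta^2$ of $\tilde a^{-1}\tilde b-1$. Thus Lemma \ref{lem:poly} applies to the operators $\tilde a$ with $\delta=4\eta^2$, and $\rk(\tilde a^{-1}\tilde b)=\rk(g)\leq m$. By Jensen's inequality, for every integer $q\geq1$,
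\begin{equation}\label{eq:coll}
\E\,\eta^{4q\rk(a^{-1}b)}\geq N^{-C_2mq},
\end{equation}
where $C_2$ is absolute.

Next we pass to an approximate pointwise stabilizer. Let
\[q=\max\left(1,\left\lceil\frac{32H}{m\log(1/\eta)}\right\rceil\right)\leq N^3,\]
and choose $v_1,\dotsc,v_q$ independently and uniformly in the unit ball of $\mathbb{C}^d$. For a subspace $V$ of dimension $l$ and $0<\zeta\leq1$, the probability that $\|P_Vv_i\|\leq\zeta$ lies between $\zeta^{2l}$ and $(d\zeta^2)^l$. By (\ref{eq:coll}), the expected proportion of pairs $a,b\in B$ with $\max_i\|(a-b)v_i\|\leq3\eta^2$ is at least $N^{-C_2mq}$.

Call $(v_i)$ \emph{bad} if some $g\in G_{2kj}$ with $\rk(g)>m/8$ moves every $v_i$ by at most $\eta^{1/2}$. In each class that contains an element with $\rk>m/8$, fix one such element. If $(v_i)$ is bad, one of these representatives $g$ has $\|P_{V_g}v_i\|\leq2N\eta^{1/2}$ for all $i$. So $(v_i)$ is bad with probability at most
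\[e^H(4dN^2\eta)^{qm/8}\leq\eta^{qm/32}\leq\tfrac12N^{-C_2mq}.\]
We can therefore fix a tuple $(v_i)$ that is not bad, and a set $B_1\subset B$ with $|B_1|\geq\frac12N^{-C_2mq}|B|$, such that $\|(a-b)v_i\|\leq6\eta^2$ for all $a,b\in B_1$ and all $i$.

Finally, take $a,b$ independent and uniform in $B_1$, and let $M=\E\,a^{-1}b$. Then $0\leq M\leq1$. Let $X\in G_{2kj}$ be a product of $k$ independent copies of $a^{-1}b$. As in (\ref{eq:diff}), $\E\|Xv_i-v_i\|^2\leq36k\eta^4=O(d\eta^2)$. Since $(v_i)$ is not bad, $\rk(X)\leq m/8$ with probability $1-O(qd\eta)$. Hence
\[\tr(1-M^k)=\E\operatorname{Re}\tr(1-X)\leq \frac m4+O(qd^2\eta)\leq0.3\,m.\]
Each eigenvalue $\leq1-1/k$ of $M$ contributes more than $0.6$ to the left side. The remaining eigenvectors thus span a subspace $W'$ of codimension $\leq m/2$, and
\[\E\|(a-b)P_{W'}\|_2^2=2\tr((1-M)P_{W'})\leq2d/k\leq\eta^2/8.\]
For some $a$, then, at least half of all $b\in B_1$ satisfy $\|(a-b)P_{W'}\|\leq\eta/2$. They form the set $B'$.
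\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jordan}]
Let $B$ be a set of representatives for the classes of $G_j$, where $4kj\leq K$. It agrees on the zero subspace. After $O(\log 2d)$ applications of Lemma \ref{lem:halve}, we reach a subset that agrees on $\mathbb{C}^d$, and hence has one element. The codimensions that occur add up to at most $2d$. If $C_1$ is large enough, we conclude that
\[H(j)\leq O(d\log N)+\tfrac12H(2kj).\]
We iterate this inequality $l=\lceil\log_2d\rceil$ times, starting at $j=1$. This is allowed, since $(2k)^l=e^{O((\log N)^3)}$. We obtain
\[H(1)\leq O(d\log N)+2^{-l}\,O(d^2\log N)=O(d\log N).\]
A translate of $A$ lies in $G_1$, so we are done.
\end{proof}

\section{What small height implies}

From here on, $n$ is larger than an absolute constant. Let $C_0$ be a large absolute constant, and define
\[K=\left\lceil e^{C_0(\log n)^3}\right\rceil,\qquad \Theta=K^{\lceil C_0\log n\rceil},\qquad R=\Theta^{100}.\]
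We assume that $s_1,\dotsc,s_r\in\G(L)$, $r=O(n^2)$, generate a Zariski-dense subgroup $\Gamma$ and are $R^{-100}$-small. Our aim is a contradiction. Let $S=\{1,s_1^{\pm1},\dotsc,s_r^{\pm1}\}$. A \emph{short relator} is a word $w\in\F$ with $|w|\leq R$ that is trivial in $\Gamma$.

We write $x\lesssim y$, or $y\gtrsim x$, to mean $x\leq n^{O(1)}y$. The implied exponent in a conclusion may depend on the implied exponents in the hypotheses, but never on $C_0$. Each statement will be used a bounded number of times. We choose $C_0$ large in terms of all the exponents that arise, and then $n$ large in terms of $C_0$.

\subsection{Eigenvalues of short words}

We begin with a familiar estimate on algebraic numbers close to $1$.

\begin{lem}\label{lem:vander}
Let $B\geq2$ be an integer. Let $\alpha\in L^*$ satisfy $\alpha^j\neq1$ for $1\leq j<B$. Then
\[\sum_{v\nmid\infty}w_v\log^+\frac1{|1-\alpha|_v}+\sum_{v\mid\infty}w_v\log^+\frac1{B|1-\alpha|_v}\leq\frac{\log B}{B-1}+Bh(\alpha).\]
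\end{lem}
\begin{proof}
Let $V=\prod_{0\leq i<j<B}(\alpha^j-\alpha^i)\neq0$ and $a_v=\max(1,|\alpha|_v)^B$. At a finite place, each factor has absolute value $\leq a_v\min(1,|1-\alpha|_v)$. At an infinite place, each factor has absolute value $\leq a_vB|1-\alpha|_v$; also, $|V|_v\leq B^{B/2}a_v^{B(B-1)/2}$, by Hadamard's inequality for the Vandermonde determinant. Apply the product formula to $V$, and divide by $B(B-1)/2$.
\end{proof}

\begin{prop}\label{prop:roots}
Let $B=n^5$.
\begin{enumerate}
\item\label{it:roots} Every eigenvalue of every $g\in S^{2R}$ is a $B!$-th root of unity.
\item\label{it:unip} The only unipotent element of $S^{2R}$ is $1$.
\item\label{it:size} $|S^R|\leq\exp(n^9)$.
\end{enumerate}
\end{prop}
\begin{proof}
The set $S^{n^2}$ spans $\End(\g)$. Thus, if $Z\in\End(\g)$ is non-zero, then $Zw$ has a non-zero eigenvalue for some $w\in S^{n^2}$. By the product formula,
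\begin{equation}\label{eq:liou}
Z\neq0\ \text{ and }\ \|Z\|_v\leq e^{c_v}\text{ for all $v$}\quad\Longrightarrow\quad\sum_vw_vc_v\geq-n^2R^{-100}.
\end{equation}

Let $g\in S^{2R}$ and $\delta_v=2R\epsilon_v$. Factor the characteristic polynomial of $g$ as $p_0p_1$, where $p_0$ collects the roots that are $B!$-th roots of unity. Since $1$ is an eigenvalue, $p_0\neq1$. Suppose that $p_1\neq1$. The projection onto $\ker p_0(g)$ along $\ker p_1(g)$ is
\[P=1-\prod_{\lambda}\left(1-\frac{p_1(g)}{p_1(\lambda)}\right),\]
where $\lambda$ runs over the roots of $p_0$, with multiplicity. Let $\theta_v$ be the minimum of $1$ and of the numbers $|1-\lambda'/\lambda|_v$ with $p_0(\lambda)=p_1(\lambda')=0$. Take $w\in S^{n^2}$, and put $Z=[P,wPw^{-1}]$. The formula for $P$ shows that
\begin{equation}\label{eq:crude}
\log\|Z\|_v\leq O(n^2)\left(\delta_v+\log\theta_v^{-1}+1_{v\mid\infty}\right).
\end{equation}
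Each ratio $\lambda'/\lambda$ has height $\leq4R^{-99}$. By Lemma \ref{lem:vander},
\[\sum_{v\nmid\infty}w_v\log\theta_v^{-1}+\sum_{v\mid\infty}w_v\log^+(B\theta_v)^{-1}=O(n^{-3}\log n).\]
Call an infinite place \emph{good} if $\theta_v\geq1/3B$ and $\delta_v\leq1/R$. The other infinite places have total weight $O(n^{-3}\log n)$. The weighted sum of the right side of (\ref{eq:crude}), over these and the finite places, is then $O(n^{-1}(\log n)^2)$.

At a good place, $g$ and $w$ are within $2/R$ of unitary operators, and the roots of $p_0$ are at distance $\geq1/4B$ from those of $p_1$. By the resolvent formula for spectral projections, $P$ and $wPw^{-1}$ are within $n^{O(1)}/R$ of orthogonal projections. The commutator of two orthogonal projections has norm $\leq1/2$, and so $\|Z\|_v\leq0.6$. By (\ref{eq:liou}), $Z=0$.

The operators $wPw^{-1}$, $w\in S^{n^2}$, span a space that contains all $\G$-conjugates of $P$. Hence these conjugates are commuting idempotents, and there are only finitely many of them. As $\G$ is connected, it commutes with $P$. This contradicts the irreducibility of $\g$, and (\ref{it:roots}) follows.

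If $g$ is unipotent, then $\|g-1\|_v\leq1/2$ at every infinite place with $\delta_v\leq1/R$. We also have $\|g-1\|_v\leq2e^{\delta_v}$ at the other infinite places, and $\|g-1\|_v\leq e^{\delta_v}$ at the finite ones. So (\ref{eq:liou}) gives (\ref{it:unip}). Lastly, $g\in S^R$ is determined by $n^2$ traces $\tr(gw)$, $w\in S^{n^2}$, each of which takes at most $(B!)^n$ values. This gives (\ref{it:size}).
\end{proof}

\subsection{Admissible families}

We may assume that $L$ contains the $B!$-th roots of unity. Let $\Sigma$ be the set of embeddings $L\to\mathbb{C}$, with the uniform measure. For any two $B!$-th roots of unity $\zeta,\zeta'$ and independent $\sigma,\sigma'\in\Sigma$,
\begin{equation}\label{eq:quant}
\Prob\left(0<|\sigma\zeta-\sigma'\zeta'|\leq\theta\right)\lesssim\sqrt\theta\qquad\text{for all $\theta>0$}.
\end{equation}
Indeed, let $\theta\leq1$. The event is empty if both orders are $\leq\theta^{-1/2}$. If, say, $\zeta$ has order $q>\theta^{-1/2}$, the probability is $O((\theta q+1)/\phi(q))$, and $q/\phi(q)\leq B$.

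\begin{defn}
A family $(u_\omega)_{\omega\in\Omega}$ of finite-dimensional unitary representations of $\F$, indexed by a finite set, is \emph{admissible} if
\begin{enumerate}
\item $\|u_\omega(w)-1\|\leq R^{-10}$ for every short relator $w$ and every $\omega$;
\item for $|w|\leq R$ and $\theta>0$, the proportion of $\omega$ for which $u_\omega(w)$ has an eigenvalue $\lambda$ with $R^{-10}<|\lambda-1|\leq\theta$ is $\lesssim\sqrt\theta$.
\end{enumerate}
\end{defn}

A family remains admissible if we restrict it to a subset of $\Omega$ of density $\gtrsim1$, or if we replace each representation by a multiple of itself.

Here is our source of such families. Let $U$ be a summand of $\g^{\otimes j}$, $j=O(1)$. Each $\sigma\in\Sigma$ gives a representation $\pi_\sigma$ of $\F$ on a complex space $U_\sigma$, which inherits a Hermitian norm from the place $v$ of $\sigma$. Let $\Sigma'$ be the set of $\sigma$ with $\epsilon_v\leq R^{-50}$. Its complement has density $\leq R^{-50}$. For $\sigma\in\Sigma'$, define a unitary representation $u_\sigma$ of $\F$ by letting $u_\sigma(s_i)$ be the unitary factor in the polar decomposition of $\pi_\sigma(s_i)$. Then
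\begin{equation}\label{eq:close}
\|u_\sigma(w)-\pi_\sigma(w)\|\leq R^{-40}\qquad\text{for $|w|\leq R$.}
\end{equation}
The same bound holds for the conjugation actions $\Ad u_\sigma$ and $\Ad\pi_\sigma$ on $\End(U_\sigma)$. By Prop.~\ref{prop:roots}(\ref{it:roots}), (\ref{eq:quant}) and (\ref{eq:close}), the two families
\begin{equation}\label{eq:fam}
(\Ad u_\sigma)_{\sigma\in\Sigma'},\qquad\left(\Ad u_\sigma\otimes\overline{\Ad u_{\sigma'}}\right)_{\sigma,\sigma'\in\Sigma'}
\end{equation}
are admissible.

\subsection{Existence of almost invariant vectors}

\begin{prop}\label{prop:vector}
There are a non-trivial irreducible summand $U$ of $\g^{\otimes j}$, $j=O(1)$, and a set $\Sigma_0\subset\Sigma'$ of density $\gtrsim1$ such that, for $\sigma\in\Sigma_0$, some unit vector $x_\sigma\in U_\sigma$ satisfies
\[\|u_\sigma(s_i)x_\sigma-x_\sigma\|\lesssim R^{-1/2}\qquad\text{for all $i$.}\]
\end{prop}
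\begin{proof}
Since $n$ is large, $\G$ is the adjoint form of $\mathrm{SL}(V)$, $\SO(V)$ or $\mathrm{Sp}(V)$. The representation $\End(V)$ of $\G$ is a quotient of $\g\otimes\g$, by matrix multiplication. Let $\psi$ be its character. For $g\in S^R$, the ratios of the eigenvalues $\lambda_i$ of a lift of $g$ are roots of unity. Hence $\psi(g)=|\sum_i\lambda_i/\lambda_1|^2$ is a totally non-negative algebraic integer.

If $\psi(g)\neq0$, its norm is $\geq1$, and so $\E_\sigma(\sigma\psi(g))^{1/8}\geq1$. By Cauchy--Schwarz, $\E_\sigma(\sigma\psi(g))^{1/4}\geq\E_\sigma(\sigma\psi(g))^{1/8}$. The last inequality also holds if $\psi(g)=0$. Thus the random variable $y=\sigma\psi(X_R)$ satisfies
\begin{equation}\label{eq:siegel}
\E\left(y^{1/4}-y^{1/8}\right)\geq0.
\end{equation}

By classical invariant theory \cite{Wey}, for $\dim V>2j$, the space of invariants in $\End(V)^{\otimes j}$ has dimension $m_j=j!$ in the linear case and $m_j=(2j-1)!!$ in the other two. These are the moments of $|Z|^2$, where $Z$ is a standard complex or real Gaussian, respectively. For $y=|Z|^2$, inequality (\ref{eq:siegel}) fails: its left side is $\Gamma(5/4)-\Gamma(9/8)<-0.03$ in the complex case, and $\pi^{-1/2}(2^{1/4}\Gamma(3/4)-2^{1/8}\Gamma(5/8))<-0.05$ in the real case. Both laws are determined by their moments. By the method of moments, there are then absolute constants $j_0$ and $c>0$ such that every $y\geq0$ obeying (\ref{eq:siegel}) has $|\E y^j-m_j|\geq c$ for some $j\leq j_0$.

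For our $y$, the difference $\E y^j-m_j$ is the sum of $\E_\sigma\tr\pi_\sigma(\mu)^R$ over the non-trivial irreducible summands $U$ of $\End(V)^{\otimes j}$. Each of these traces has absolute value $\leq\dim U\lesssim1$, by Prop.~\ref{prop:roots}(\ref{it:roots}). So, for some $U$, we have $|\tr\pi_\sigma(\mu)^R|\gtrsim1$ on a set $\Sigma_0\subset\Sigma'$ of density $\gtrsim1$. By (\ref{eq:close}), $u_\sigma(\mu)$ then has an eigenvalue $\geq1-O((\log n)/R)$. Take for $x_\sigma$ a corresponding eigenvector, and use (\ref{eq:diff}) with $j=1$.
\end{proof}

\section{Finding a translation}\label{sec:trans}

Let $(u_\omega)_{\omega\in\Omega}$ be admissible. Let $u$ be the direct sum of the $u_\omega$. It acts on the space $\cH$ of tuples $x=(x_\omega)$, with norm $\|x\|^2=\E_\omega\|x_\omega\|^2$. Fix integers $k\geq1$ and $t$ with
\[K^{300}k\leq t\leq R.\]
A \emph{cocycle} is a map $b:\F\to\cH$ with $b(ww')=b(w)+u(w)b(w')$. Its values on the $s_i$ can be prescribed freely. Throughout this section $b$ is a \emph{slow} cocycle, by which we mean that
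\begin{enumerate}
\item $\|b_\omega(s_i)\|\lesssim1$ for all $\omega$ and $i$;
\item $\|b(w)\|\leq1/R$ for every short relator $w$;
\item $\|\E\,b(X_1)\|\leq t^{-2}$.
\end{enumerate}

\subsection{Covariance operators}

For an operator $Z$ on $\cH$, let $\cM Z=\E\,u(X_1)Zu(X_1)^*$. Define $Q_0=\E\,b(X_1)b(X_1)^*$ and, for $j\geq1$,
\begin{equation}\label{eq:res}
Q_j=(1+j(1-\cM))^{-1}Q_0=\sum_{i\geq0}\frac{j^i}{(j+1)^{i+1}}\,\cM^iQ_0.
\end{equation}
These operators are positive and have the same trace, which is $\lesssim1$. From the series we see that
\begin{equation}\label{eq:cesaro}
\sum_{i<k}\cM^iQ_0\leq6k\,Q_k.
\end{equation}

Call a Hermitian operator $T$ \emph{stable} if $\|T\|\lesssim1$ and $\|[u(s_i),T]\|_2\lesssim t^{-1/2}$ for all $i$. For such a $T$, (\ref{eq:diff}) gives $\E\|[u(X_j),T]\|_2^2\lesssim j/t$. It follows that
\begin{equation}\label{eq:trace}
|\tr(TZT)-\tr(TQ_0T)|\lesssim\sqrt{k/t}
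\end{equation}
for $Z=Q_k$ and for $Z=\cM^iQ_0$, $i\leq k$.

The operator $Q_t$ is stable, since $\tr(Q_t\cdot(1-\cM)Q_t)=t^{-1}\tr(Q_t(Q_0-Q_t))\lesssim1/t$. Let $\kappa\gtrsim1$. The interval $[\kappa,2\kappa]$ contains a subinterval of length $\gtrsim1$ free of eigenvalues of $Q_t$. Let $P$ be the spectral projection of $Q_t$ for the eigenvalues above this subinterval. We call $P$ a \emph{cut-off at level $\kappa$}. It is stable by (\ref{eq:lip}), it has rank $\lesssim1$, and
\[\kappa P\leq Q_t,\qquad\|(1-P)Q_t\|\leq2\kappa.\]

Vectors in the range of $P$ cannot be concentrated on few $\omega$. We will use this fact in the following form. For $|w|\leq R$, let $\Pi_w(\theta)$ be the spectral projection of $u(w)$ for the set $\{z:R^{-10}<|z-1|\leq\theta\}$. By admissibility, it is supported on a proportion $\lesssim\sqrt\theta$ of $\Omega$. Now $Q_t$ is an average of operators $yy^*$ with $\|y_\omega\|\lesssim1$ for all $\omega$. Therefore
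\begin{equation}\label{eq:spread}
\|\Pi_w(\theta)P\|^2\leq\kappa^{-1}\tr(\Pi_w(\theta)Q_t)\lesssim\sqrt\theta.
\end{equation}

\subsection{Many displacements, few rotations}

Call a set $A\subset\F$ \emph{typical} if $\Prob(X_j\notin A)\leq1/K$ for all $0\leq j\leq Kk$.

\begin{lem}\label{lem:many}
Let $T$ be stable, with $TQ_kT\leq1$ and $\tr(TQ_0T)\geq D\gtrsim1$. Let $\Lambda$ be an integer with $4\leq\Lambda\lesssim1$. Then every typical set contains at least $\Lambda^{D/1000}$ words $w$ for which the vectors $Tb(w)$ are at mutual distances $\geq\frac12\sqrt{kD}$.
\end{lem}
\begin{proof}
Let $A$ be typical. Remove from it all $w$ with $\|[u(w),T]\|>K^{-100}$. We still have $\Prob(X_j\notin A)\leq2/K$ for $j\leq Kk$.

By the cocycle identity, $b(X_k)$ is a sum of $k$ increments of norm $\lesssim1$, whose conditional expectations have norm $\leq t^{-2}$. Hence $\|\E\,b(X_k)\|\leq1/t$ and $\E\|b(X_k)\|^4\lesssim k^2$. Moreover, $\E\,b(X_k)b(X_k)^*$ differs from $\sum_{i<k}\cM^iQ_0$ by $\lesssim k/t$ in trace norm.

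Let $Y(w)=2(kD)^{-1/2}Tb(w)$, and let $\nu$ be the law of $X_k$. The increment of $Y$ at $g\in A$ is $\xi=2(kD)^{-1/2}Tu(g)b(X_k)$. We can interchange $T$ and $u(g)$ with an error of norm $\leq K^{-100}$. By (\ref{eq:cesaro}) and (\ref{eq:trace}),
\[\|\E\xi\|\lesssim\frac1t,\qquad\E\|\xi\|^2\geq1,\qquad\E\|\xi\|^4\lesssim1,\qquad\E|\langle\xi,x\rangle|^2\leq\frac{25}{D}\|x\|^2.\]
Apply Lemma \ref{lem:spread} with $D/25$ in place of $D$ and with a suitable $N=n^{O(1)}$. The number $M$ there is $n^{O(1)}\leq K/8$, so the walk stays in $A$ with the required probability.
\end{proof}

\begin{cor}\label{cor:dim}
If $T$ is stable and $TQ_kT\leq\lambda$, where $\lambda\gtrsim1$, then $\tr(TQ_0T)\leq n^{10}\lambda$.
\end{cor}
\begin{proof}
Otherwise, apply Lemma \ref{lem:many} to $\lambda^{-1/2}T$, with $D=n^{10}$, $\Lambda=4$ and the set of all words of length $\leq Kk$. Since $b$ nearly vanishes on short relators, the words we obtain are distinct in $\Gamma$. This contradicts Prop.~\ref{prop:roots}(\ref{it:size}).
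\end{proof}

We can now bring in Theorem \ref{thm:jordan}.

\begin{prop}\label{prop:trans}
Let $P$ be a cut-off of rank $m\geq1$. Assume that there is a stable operator $T=TP$ with $TQ_kT\leq1$ and $\tr(TQ_0T)\geq m/4$. Then there is a $g\in\F$ with $|g|\leq t$ such that
\[\|(u(g)-1)P\|\leq K^{-48},\qquad\|Pb(g)\|\gtrsim\sqrt k,\qquad\|b(g)\|\leq2K^2\sqrt k.\]
In particular, $g$ is non-trivial in $\Gamma$.
\end{prop}
\begin{proof}
Let $W$ be the range of $P$, and $J:W\to\cH$ the inclusion. Since $P$ is stable, there are unitary operators $\rho(s_i)$ on $W$ with $\|u(s_i)J-J\rho(s_i)\|_2\lesssim t^{-1/2}$. They define a representation $\rho$ of $\F$. Put
\[\ell(w)=\|u(w)J-J\rho(w)\|_2+\|[u(w),T]\|_2.\]
Each summand is the displacement of a vector in a unitary representation of $\F$. Thus $\ell$ is symmetric and subadditive, and $\E\,\ell(X_j)^2\lesssim j/t$ by (\ref{eq:diff}). We also have $\E\|b(X_j)\|^2\lesssim j$ for $j\leq t$. By Markov's inequality, the set
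\[A=\left\{w\in\F:|w|\leq Kk,\ \ \|b(w)\|\leq K^2\sqrt k,\ \ \ell(w)\leq K^{-100}\right\}\]
is typical.

Let $w\in(A^{-1}A)^K$, so that $|w|\leq R$ and $\ell(w)\leq2K^{-99}$. Let $x$ be a unit eigenvector of $\rho(w)$ with eigenvalue $\lambda$, and suppose that $\theta=|\lambda-1|$ exceeds $K^{-49}$. Then $\|(u(w)-\lambda)x\|\leq\theta/4$, and so $\|\Pi_w(2\theta)x\|\geq1/2$. By (\ref{eq:spread}), $\theta\gtrsim1$.

Theorem \ref{thm:jordan} therefore applies to $\rho(A)$, with $N=n^{O(1)}$. It splits $\rho(A)$ into $n^{O(m)}$ sets of diameter $\leq1/K$. By the previous paragraph, their diameters are in fact $\leq K^{-49}$. Now use Lemma \ref{lem:many} with $D=m/4$ and with $\Lambda$ a large enough power of $n$. By pigeonhole, there are $w_1,w_2\in A$ such that
\[\|\rho(w_1)-\rho(w_2)\|\leq K^{-49},\qquad\|Tb(w_2)-Tb(w_1)\|\geq\sqrt k/4.\]
Let $g=w_1^{-1}w_2$. The first inequality, together with $\ell(g)\leq2K^{-100}$, bounds $\|(u(g)-1)P\|$. Since $b(w_2)-b(w_1)=u(w_1)b(g)$, we have $\|b(g)\|\leq2K^2\sqrt k$. Interchanging $T$ and $u(w_1)$, we get $\|Tb(g)\|\geq\sqrt k/5$, and so $\|Pb(g)\|\gtrsim\sqrt k$.
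\end{proof}

\section{Main argument}

Proposition \ref{prop:vector} provides small eigenvalues of $1-u_\sigma(\mu)$. We have to distinguish two ranges. For an eigenvalue well above the error made in passing from $\pi_\sigma$ to $u_\sigma$, a translation amounts to a small rotation, which admissibility forbids. For smaller eigenvalues, a translation could come from a Jordan block of $\pi_\sigma(g)$. That range calls for a different argument.

\subsection{The case of intermediate eigenvalues}\label{subs:middle}

\begin{prop}\label{prop:middle}
Let $(u_\omega)_{\omega\in\Omega}$ be admissible, and let $c=O(1)$. The proportion of $\omega$ for which $1-u_\omega(\mu)$ has an eigenvalue in $[1/R,1/\Theta]$ is at most $n^{-c}$.
\end{prop}
\begin{proof}
Suppose not. Restricting the family, we may assume that every $\omega$ has such an eigenvalue $\lambda_\omega$, with unit eigenvector $x_\omega$. Define
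\[b_\omega(w)=\frac{u_\omega(w)x_\omega-x_\omega}{\sqrt{2\lambda_\omega}}.\]
Then $\E\|b_\omega(X_1)\|^2=1$ and $\|\E\,b_\omega(X_1)\|\leq\Theta^{-1/2}$. So $\tr Q_0=1$, and $b$ is slow for every $t\leq\Theta^{1/4}$.

Consider the times $t_j=K^{300j}$, $0\leq j\leq20\log n$. They are all $\leq\Theta^{1/4}K^{-300}$. By Cor.~\ref{cor:dim} with $T=1$, we have $n^{-11}\leq\|Q_{t_j}\|\leq1$ for each of them. Hence there are consecutive times $k=t_j$, $t=t_{j+1}$ such that $\|Q_t\|>\lambda/2$, where $\lambda=\|Q_k\|$.

Let $P$ be a cut-off at level $\lambda/4$. Its rank $m$ is positive. Since $P$ corresponds to the $m$ largest eigenvalues of $Q_t$, we have $\tr(P\cdot\cM Q_t)\leq\tr(PQ_t)$. By (\ref{eq:res}), $Q_0=Q_t+t(Q_t-\cM Q_t)$, and so
\[\tr(PQ_0)\geq\tr(PQ_t)\geq m\lambda/4.\]
Proposition \ref{prop:trans} thus applies with $T=\lambda^{-1/2}P$. Let $g$ be the word it provides, and let $y=Pb(g)$.

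Let $\Pi_0,\Pi_1,\Pi_2$ be the spectral projections of $u(g)$ for the sets on which $|z-1|$ lies in $[0,R^{-10}]$, $(R^{-10},K^{-24}]$ and $(K^{-24},2]$, respectively. The formula for $b$ gives $\|\Pi_0b(g)\|\leq R^{-9}$. By (\ref{eq:spread}), $\|\Pi_1y\|\lesssim K^{-6}\|y\|$. Since $\|(u(g)-1)y\|\leq K^{-48}\|y\|$, we also have $\|\Pi_2y\|\leq K^{-24}\|y\|$. Therefore
\[\|y\|^2=\langle b(g),y\rangle\lesssim\left(R^{-9}+K^{-6}\|b(g)\|\right)\|y\|\lesssim K^{-4}\sqrt k\,\|y\|.\]
This contradicts $\|y\|\gtrsim\sqrt k$.
\end{proof}

\subsection{The case of very small eigenvalues}\label{subs:tiny}

Let $U$ and $\Sigma_0$ be as in Prop.~\ref{prop:vector}. Let $\Omega$ be the set of $\sigma\in\Sigma_0$ for which $1-\Ad u_\sigma(\mu)$ has no eigenvalue in $[1/R,1/\Theta]$. By Prop.~\ref{prop:middle}, $\Omega$ contains at least half of $\Sigma_0$.

For $\sigma\in\Omega$, give $E=\End(U_\sigma)$ and $E^r$ their Hilbert--Schmidt norms. Define $\partial,\partial_u:E\to E^r$ by
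\[\partial Y=\left(\Ad\pi_\sigma(s_i)Y-Y\right)_i,\qquad\partial_uY=\left(\Ad u_\sigma(s_i)Y-Y\right)_i.\]
Then $\|\partial-\partial_u\|\leq R^{-39}$ and $\partial_u^*\partial_u=4r(1-\Ad u_\sigma(\mu))$. Let $E^+$ be the sum of the eigenspaces of $1-\Ad u_\sigma(\mu)$ with eigenvalue $>1/\Theta$. All other eigenvalues are $<1/R$. Every $z\in E^r$ has a unique decomposition
\begin{equation}\label{eq:hodge}
z=\partial_uY+z^\circ,\qquad Y\in E^+,\quad z^\circ\perp\partial_uE^+.
\end{equation}
It satisfies $\|Y\|_2\leq\Theta^{1/2}\|z\|_2$ and $\|\partial_u^*z^\circ\|_2\lesssim R^{-1/2}\|z\|_2$. Commutators with elements of $E^r$ will be taken entry by entry.

\begin{prop}\label{prop:proj}
For some $\sigma\in\Omega$ there is an orthogonal projection $p_0\neq0,1$ on $U_\sigma$ such that $\|\partial p_0\|_2\leq\Theta^{-3}$ and
\[\|[p_0,z^\circ]\|_2\leq\frac{\|z\|_2}{100}\qquad\text{for every $z\in\partial E$.}\]
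\end{prop}
\begin{proof}
Set $k=\Theta^8$ and $t=\Theta^9$. For $\sigma\in\Omega$, let $z$ run over an orthonormal basis of $\partial E$. Each tuple $z^\circ$ defines a cocycle for $\Ad u_\sigma$, taking the value $z_i^\circ$ at $s_i$. Let $b_\sigma$ be the direct sum of these cocycles. Then $b=(b_\sigma)$ is a cocycle for an admissible family indexed by $\Omega$, and we use the notation of \S\ref{sec:trans} for it.

The cocycle $b$ is slow. Indeed, the mean at $X_1$ of the cocycle defined by $z^\circ$ is $-\partial_u^*z^\circ/4r$, of norm $\lesssim R^{-1/2}$. As for short relators, the cocycle defined by $z$ for $\Ad\pi_\sigma$ vanishes on them exactly. By (\ref{eq:close}) and (\ref{eq:hodge}), the one defined by $z^\circ$ for $\Ad u_\sigma$ has norm $\leq R^{-38}$ on them.

Let $\kappa=n^{-c}$, where $c$ is a constant to be chosen below. We can regard $Q_0$ as a function on $\Omega^2$, with values $\E\,b_\sigma(X_1)\otimes\overline{b_{\sigma'}(X_1)}$ of norm $\lesssim1$. On each fiber, $\cM$ is the image of $\mu$ under a multiple of a member of the second family in (\ref{eq:fam}). For $x\geq0$ outside $[1/R,1/\Theta]$,
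\[\left|\frac1{1+kx}-\frac1{1+tx}\right|\leq\frac\Theta k+\frac tR.\]
Hence, by (\ref{eq:res}) and Prop.~\ref{prop:middle},
\begin{equation}\label{eq:flat}
\|Q_k-Q_t\|_2\leq\kappa/4.
\end{equation}

Let $P$ be a cut-off at level $\kappa$. Then $(1-P)Q_k(1-P)\leq3\kappa$. By Cor.~\ref{cor:dim} and (\ref{eq:trace}), applied to $1-P$,
\begin{equation}\label{eq:tail}
\tr\left((1-P)\cM^kQ_0\right)\leq4n^{10}\kappa.
\end{equation}
We claim that there is a $g\in\F$, non-trivial in $\Gamma$, with $|g|\leq t$ and $\|(u(g)-1)P\|\leq K^{-48}$. If $P=0$, any non-trivial generator will do. Otherwise, let $T$ equal $(2Q_t)^{-1/2}$ on the range of $P$ and $0$ on its complement. This operator is stable by (\ref{eq:lip}), and $\frac38P\leq TQ_kT\leq\frac58P$ by (\ref{eq:flat}). In view of (\ref{eq:trace}), Prop.~\ref{prop:trans} applies and proves the claim.

Write $g'=X_k^{-1}gX_k$, and let $s$ be an independent element of law $\mu$. By the claim and (\ref{eq:tail}),
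\begin{equation}\label{eq:fixes}
\E\|(u(g')-1)b(s)\|^2=\tr\left((u(g)-1)(\cM^kQ_0)(u(g)-1)^*\right)\leq n^{11}\kappa.
\end{equation}
Consider the positive operator
\[\Delta_\sigma=\E\left(2-u_\sigma(g')-u_\sigma(g')^{-1}\right)\]
on $U_\sigma$. By (\ref{eq:fixes}) and Markov's inequality, for at least three quarters of all $\sigma\in\Omega$,
\begin{equation}\label{eq:commutes}
\|[\Delta_\sigma,z^\circ]\|_2\leq n^7\sqrt\kappa\,\|z\|_2\qquad\text{for every $z\in\partial E$.}
\end{equation}

Let us check that $\Delta_\sigma$ is far from being a scalar. On the one hand, $|g'|\leq3t$, and so the vector of Prop.~\ref{prop:vector} satisfies $\langle\Delta_\sigma x_\sigma,x_\sigma\rangle\lesssim t^2/R$. On the other hand, $\tr\Delta_\sigma=\|u_\sigma(g)-1\|_2^2$. The representation $U$ is faithful, and $g$ is not unipotent, by Prop.~\ref{prop:roots}(\ref{it:unip}). So $g$ has an eigenvalue $\zeta\neq1$ on $U$. By (\ref{eq:quant}) with $\zeta'=1$, we have $\tr\Delta_\sigma\geq n^{-c_1}$ for at least half of all $\sigma\in\Omega$. For these $\sigma$, two consecutive eigenvalues of $\Delta_\sigma$ differ by at least $n^{-c_2}$. The constants $c_1,c_2$ depend only on our bounds for $\dim U$ and for the density of $\Omega$. In particular, they do not depend on $c$, and we may choose $c=2c_2+16$.

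Fix a $\sigma$ that has such a gap and satisfies (\ref{eq:commutes}). Let $p_0$ be the spectral projection of $\Delta_\sigma$ below the gap. The bound on $[p_0,z^\circ]$ follows from (\ref{eq:lip}) and (\ref{eq:commutes}). Finally, $\Delta_\sigma$ is the image under $\Ad u_\sigma(\mu)^k$ of an operator of Hilbert--Schmidt norm $\lesssim1$. Since $(1-x)x^{2k}\leq1/k$ on $[0,1]$, we get $\|\partial_u\Delta_\sigma\|_2\lesssim k^{-1/2}=\Theta^{-4}$. By (\ref{eq:lip}) again, $\|\partial p_0\|_2\leq\Theta^{-3}$.
\end{proof}

\section{Iteration}

It remains to correct $p_0$ to an idempotent that is exactly invariant. We keep the notation of \S\ref{subs:tiny}, with $\sigma$ and $p_0$ as in Prop.~\ref{prop:proj}.

\begin{lem}\label{lem:newton}
Let $p\in E$ be an idempotent with $\|p-p_0\|_2\leq1/\Theta$ and $\delta=\|\partial p\|_2\leq\Theta^{-3}$. Then there is an idempotent $p'$ with
\[\|\partial p'\|_2\leq\delta/2,\qquad\|p'-p\|_2\leq10\,\Theta^{1/2}\delta.\]
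\end{lem}
\begin{proof}
Decompose $z=\partial p$ as $\partial_uY+z^\circ$, following (\ref{eq:hodge}). Then $\|Y\|_2\leq\Theta^{1/2}\delta$. Let
\[\Phi(Z)=[p,[p,Z]]=pZ+Zp-2pZp.\]
Each $p+z_i$ is an idempotent, and so $z_i=pz_i+z_ip+z_i^2$. This gives $\Phi(z_i)=z_i-z_i^2+2pz_i^2p$, whence $\|z-\Phi(z)\|_2\leq4\delta^2$. By Prop.~\ref{prop:proj},
\[\|\Phi(z^\circ)\|_2\leq3\,\|[p,z^\circ]\|_2\leq\delta/10.\]
Since $\Ad\pi_\sigma(s_i)$ is an algebra automorphism that moves $p$ by at most $\delta$,
\[\|\partial\Phi(Y)-\Phi(\partial_uY)\|_2\lesssim(\delta+R^{-39})\|Y\|_2.\]
Together, these three bounds show that $\|z-\partial\Phi(Y)\|_2\leq\delta/5$.

Let $p'=e^{[p,Y]}\,p\,e^{-[p,Y]}$. Then $p'=p-\Phi(Y)+O(\|Y\|_2^2)$. This gives the bound on $p'-p$, and also
\[\|\partial p'\|_2\leq\delta/5+n^{O(1)}\Theta\delta^2\leq\delta/2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
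Start at $p_0$, and apply Lemma \ref{lem:newton} repeatedly. The total distance travelled is at most $20\,\Theta^{-5/2}<1/\Theta$, so the hypotheses continue to hold. The sequence converges to an idempotent $p_\infty\neq0,1$ with $\partial p_\infty=0$. Thus $p_\infty$ commutes with $\Gamma$. This is impossible, as $\Gamma$ is Zariski dense and $U$ is irreducible.

We have shown that, for $n$ larger than an absolute constant, the elements provided by Lemma \ref{lem:reduce} are not $R^{-100}$-small. Hence
\[d^{O(1)}\hh(F)\geq R^{-100}=e^{-O((\log n)^4)}.\]
If instead $n$ is bounded, we note that $\epsilon$-small elements form a set of normalized height $\leq\epsilon$. Theorem \ref{thm:bre} then gives $d^{O(1)}\hh(F)\geq\epsilon_n$, which is bounded below by an absolute constant. Since $n\leq d^2$ and $d\geq2$, the theorem follows in both cases.
\end{proof}

\end{document}
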